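\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title{Block Diagonal Matrices and Reduced Group $C^*$-Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every separable residually finite dimensional $C^*$-algebra embeds into the reduced $C^*$-algebra of a finitely generated group. Hence every separable operator space embeds completely isometrically into such an algebra, and there is a finitely generated group whose reduced $C^*$-algebra fails the Banach space approximation property. The proof combines Krivine's Gaussian argument for Grothendieck's theorem with graphical small cancellation and random linear codes.
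\end{abstract}

The Grothendieck type factorization of \cite{JP,PS} holds for completely bounded bilinear forms on exact operator spaces. Pisier \cite{P1} showed that it persists for the larger class of subexponential spaces. The examples that mark out this class can all be obtained by taking block diagonal sums of larger and larger matrices. Independent Gaussian blocks generate a $C^*$-algebra $A(\omega)$ that is subexponential and not exact. Other blocks give spaces such as $OH$, which is not subexponential and for which the factorization fails. Thus these examples live in \emph{residually finite dimensional} (RFD) $C^*$-algebras, that is, in subalgebras of products of matrix algebras.

Reduced group $C^*$-algebras have seemed to lie at the opposite end of the scale. Haagerup \cite{H} proved that $C^*_r(F_n)$, with $F_n$ a free group, has the metric approximation property. The first non-exact $C^*_r(G)$ had to wait for Gromov's groups \cite{Gro}, later constructed more simply by Osajda \cite{Os}. The first that are not locally reflexive were found this year by P.~Dong and Z.~Dong \cite{DD}, while Zhao and Z.~Dong \cite{ZD} found one that is locally reflexive and not exact. It is natural to ask how much of what can be done with block diagonal matrices can be done inside a reduced group $C^*$-algebra, and whether subspaces of these algebras obey some weak form of exactness, such as subexponentiality. Our main result is that there is no restriction at all.

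\begin{thm}\label{main}
For any separable RFD $C^*$-algebra $A$ there are a finitely generated group $G$ and an injective $*$-homomorphism $A\to C^*_r(G)$.
\end{thm}

The embedding is not claimed to be unital. The theorem applies to $A(\omega)$, and also to the \emph{full} $C^*$-algebra $C^*(F_\infty)$, which is RFD by \cite{Ch}. It has the following consequences.

\begin{cor}\label{cos}
Any separable operator space embeds completely isometrically into $C^*_r(G)$ for some finitely generated group $G$.
\end{cor}

In particular, each growth function $N\mapsto K_E(N,C)$ in the sense of \cite{P1} is realized by a subspace $E$ of a reduced group $C^*$-algebra, and the factorization theorem of \cite{JP,PS} does not extend to such subspaces.

\begin{cor}\label{cap}
There is a finitely generated group $G$ such that the Banach space $C^*_r(G)$ fails the approximation property.
\end{cor}

We know of no earlier group with this property. The \emph{operator space} approximation property was known to fail for non-exact groups, and also for $SL_3(\Z)$ by \cite{LdS}, but those arguments give no information on finite rank maps that are merely bounded.

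The proof of Theorem \ref{main} has two independent halves. In \S\ref{s2} we embed $A$ into a $C^*$-algebra generated by finitely many block diagonal sums of \emph{permutation} matrices. The key is Krivine's argument \cite{K}, which exhibits any real contraction as a corner of a doubly stochastic matrix, up to a universal factor.

In \S\S\ref{s3}--\ref{s5} we embed any such permutation algebra into some $C^*_r(G)$. We turn the permutations into finite graphs $X_N$ of large girth, and use \cite{Os} to place these in the Cayley graph of a group $\Gamma$. We then let the Cayley graph carry a configuration of symbols, which can mark a copy of $X_N$. If all configurations were allowed, as in a wreath product, some of them would mark a copy with only a few defects. These would destroy the spectral gap that we need in order to isolate the marked copies. So we require the configuration to restrict, on each copy of $X_N$, to a word of a random linear code. A copy is then either marked completely or marked on a small part only. Since the constraints are linear, the allowed configurations form the dual of an abelian group $\Lambda$, and we take $G=\Lambda\rtimes\Gamma$.

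Several ingredients come from earlier work. Spectral projections attached to expanders go back to Higson, Lafforgue and Skandalis \cite{HLS}. Encoding graphs in abelian extensions, including the use of invariant subspaces of configurations, is due to Austin \cite{Au} in connection with the Atiyah problem (see also \cite{Gra}). The dilation of a doubly stochastic matrix used in \S\ref{s2} is the one behind the zig-zag product \cite{RVW}. The closest operator algebraic results that we know are \cite{DD}, on wreath products over non-exact groups, and Ozawa's paper \cite{Oz}, on embedding products of matrix algebras into Roe type algebras.

Our construction also produces a projection of irrational trace in $C^*_r(G)$, so that the Baum--Connes assembly map of $G$ is not onto (Corollary \ref{ctr}). We recall that a counterexample of this kind was announced by OpenAI in 2026, but we have not been able to consult that work. It may well rest on a similar device. We claim no priority for Corollary \ref{ctr}, or for the idea of forcing a spectral gap by means of an abelian extension.

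\section{Background}\label{s1}

We refer to \cite{BO} for $C^*$-algebras and to \cite{P2} for operator spaces. We write $\prod M_{n(N)}$ for the $C^*$-algebra of bounded sequences $(x_N)_{N\ge1}$ with $x_N\in M_{n(N)}$. A separable $C^*$-algebra is RFD iff it embeds into such a product.

For a finite set $W$, let $\ell_2^0(W)\subset\ell_2(W)$ be the orthogonal complement of the constants. We identify a permutation $\sigma$ of $W$ with the unitary $\delta_w\mapsto\delta_{\sigma w}$.

\begin{dfn}
Let $k\ge1$. For each $N\ge 1$ let $\sigma_{1,N},\dots,\sigma_{k,N}$ be permutations that generate a transitive group on a finite set $W_N$. The $C^*$-subalgebra of $\prod B(\ell_2(W_N))$ generated by the $k$ unitaries $\sigma_j=(\sigma_{j,N})_N$ will be called a \emph{permutation algebra}.
\end{dfn}

We denote by $g(X)$ the girth of a graph $X$. Paths never backtrack, and a cycle is a simple closed path. We use the graphs of Lubotzky, Phillips and Sarnak.

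\begin{thm}[\cite{LPS}]\label{lps}
Let $p\equiv1\pmod4$ be a prime and let $m=(p+1)/2$. For each large enough prime $q\equiv1\pmod{4p}$, the group $Q=PSL_2(\F_q)$ contains elements $t_1,\dots,t_m$ with the following properties. The Cayley graph of $Q$ relative to the $t_j^{\pm1}$ is simple and $(p+1)$-regular, its girth is at least $2\log_pq$, and its adjacency operator has norm at most $2\sqrt p$ on $\ell_2^0(Q)$.
\end{thm}

Throughout the paper we fix
$$\lambda=1/100.$$
To \emph{label} a graph by a finite alphabet $S$ is to give each edge an orientation and a letter $s\in S$. An edge crossed against its orientation reads $s^{-1}$. We call a labelling of a sequence of graphs $(X_N)$ \emph{admissible} if it satisfies two conditions. Distinct edges leaving the same vertex read distinct elements of $S\cup S^{-1}$. The word read on a path of length $\ge\lambda g(X_N)$ in $X_N$ is read on no other path in any of the graphs.

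\begin{thm}[{\cite[Theorem 1]{Os}}]\label{osa}
Let $(X_N)$ be finite connected graphs of uniformly bounded degree such that $\sup_N\diam X_N/g(X_N)<\infty$ and
\begin{equation}\label{girth}
1<\lfloor\lambda g(X_1)\rfloor<\lfloor\lambda g(X_2)\rfloor<\cdots .
\end{equation}
Then $(X_N)$ has an admissible labelling by a finite alphabet.
\end{thm}

Given an admissible labelling, let $\Gamma$ be the group generated by $S$ subject to the words read on the cycles of the $X_N$. Its unit is denoted by $e$. Its Cayley graph has an edge labelled $s$ from $x$ to $xs$, for all $x\in\Gamma$ and $s\in S$. For each choice of the image of one vertex there is a unique label preserving map from $X_N$ to the Cayley graph. The images of these maps are called \emph{relators}. We need two standard facts of graphical small cancellation theory, due to Ollivier, Gruber and Sisto; see \cite[Lemmas 2.4 and 2.15]{GS}.

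\begin{itemize}
\item[(F1)] These maps are isometric embeddings. Relators are convex: a geodesic with both ends in a relator lies in it.
\item[(F2)] Any cycle of the Cayley graph bounds a van Kampen diagram, homeomorphic to a disc, with the following property. The boundary of each face is mapped bijectively onto a cycle of some relator $Y$, and each interior arc on this boundary has length $<\lambda g(Y)$.
\end{itemize}

Here an \emph{arc} is a maximal path whose inner vertices have degree $2$ in the diagram. The Cayley graph has no loops, since a letter either labels an edge of some $X_N$ or generates a free factor. By (F1), a geodesic meets a relator in a subpath, if at all. By (F1) and admissibility, the images $Y,Y'$ of two distinct label preserving maps satisfy
\begin{equation}\label{piece}
\diam(Y\cap Y')<\lambda\min\{g(Y),g(Y')\}.
\end{equation}
In particular $Y\ne Y'$, so each relator is identified with one $X_N$ in exactly one way.

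Lastly, let $\Gamma$ act on a countable abelian group $\Lambda$, with compact dual $Z$, and let $G=\Lambda\rtimes\Gamma$. Then $C^*_r(G)=C(Z)\rtimes_r\Gamma$. We denote by $u_y$ $(y\in\Gamma)$ the canonical unitaries. For $z\in Z$, let $\pi_z$ be the representation on $\ell_2(\Gamma)$ given by
$$\pi_z(f)\delta_x=f(x^{-1}z)\,\delta_x,\qquad \pi_z(u_y)\delta_x=\delta_{xy^{-1}}\qquad(f\in C(Z),\ x,y\in\Gamma).$$
The norm and the canonical trace of $C^*_r(G)$ are given by
\begin{equation}\label{cross}
\|a\|=\sup_{z\in Z}\|\pi_z(a)\|,\qquad \tau(a)=\int_Z\langle\pi_z(a)\delta_e,\delta_e\rangle\,dz,
\end{equation}
where $dz$ is the Haar probability.

\section{From contractions to permutations}\label{s2}

Let $\Omega_n=\{-1,1\}^n$, with coordinate functions $\varepsilon_1,\dots,\varepsilon_n$. Let $J_n:\C^n\to\ell_2^0(\Omega_n)$ be the isometry taking the $i$-th basis vector to $2^{-n/2}\varepsilon_i$. Define $c$ by $\sinh c=1$, and let $K=\pi/(2c)$ be Krivine's constant. The next lemma is a reformulation of the argument of \cite{K}.

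\begin{lem}\label{kri}
For any real $n\times n$ matrix $b$ with $\|b\|\le1$ there is a doubly stochastic matrix $M$, indexed by $\Omega_n$, such that $J_n^*MJ_n=b/K$.
\end{lem}

\begin{proof}
Let $\rho_{il}=\sin(cb_{il})$. The entrywise powers of $b$ are compressions of its tensor powers, so they are contractions. Expanding the sine we get $\|\rho\|\le\sinh c=1$. Hence there are jointly Gaussian vectors $\xi,\eta$, each standard in $\mathbb R^n$, with $\E\,\xi_i\eta_l=\rho_{il}$. Their sign vectors $x,y$ are each uniform on $\Omega_n$. Since $c<\pi/2$, Grothendieck's identity gives
$$\E\,x_iy_l=\frac2\pi\arcsin\rho_{il}=b_{il}/K.$$
Take for $M$ the joint law of $(x,y)$ multiplied by $2^n$. It is doubly stochastic, and the $(i,l)$ entry of $J_n^*MJ_n$ is $\E\,x_iy_l$.
\end{proof}

\begin{thm}\label{perm}
Any separable RFD $C^*$-algebra embeds into a permutation algebra.
\end{thm}

\begin{proof}
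Let $A\subset\prod M_{n(N)}$ be separable. We first reduce to three generators. Take entrywise real and imaginary parts of a dense sequence in $A$ and rescale them. This gives elements $a_0,a_1,\dots$ of the product, each a sequence of real contractions, whose closed linear span contains $A$. Index the matrix units of $M_N$ by $0,\dots,N-1$, let $s_N$ be the cyclic shift, and set
$$b_{1,N}=\sum_{i<N}a_{i,N}\otimes e_{ii},\qquad b_{2,N}=1\otimes s_N,\qquad b_{3,N}=1\otimes e_{00}.$$
These are real contractions of size $n'=Nn(N)$. For $N>i$, the $N$-th block of $b_3b_2^{-i}b_1b_2^ib_3$ is $a_{i,N}\otimes e_{00}$. So $a\mapsto(a_N\otimes e_{00})_N$ embeds $A$ into the $C^*$-algebra $B$ generated by $b_1,b_2,b_3$ and all sequences tending to $0$ in norm. It suffices to embed $B$.

Fix $N$ and write $\Omega=\Omega_{n'}$ and $J=J_{n'}$. Lemma \ref{kri} gives doubly stochastic matrices $M_1,M_2,M_3$ with $J^*M_jJ=b_{j,N}/K$. Let $M_0$ be the $n'$-th tensor power of $\left(\begin{smallmatrix}3/4&1/4\\1/4&3/4\end{smallmatrix}\right)$. It is doubly stochastic and self-adjoint, its eigenvalues are powers of $1/2$, and its spectral projection for the eigenvalue $1/2$ is $JJ^*$.

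Let $I$ be one of the groups in Theorem \ref{lps} with $p=5$. By Birkhoff's theorem each $M_j$ is a convex combination of permutations. So if $I$ is large enough, there are permutations $\theta_{j,i}$ of $\Omega$ $(0\le j\le3,\ i\in I)$ such that
$$M_j'=|I|^{-1}\sum_{i\in I}\theta_{j,i}\qquad\text{satisfies}\qquad\|M'_j-M_j\|\le1/N.$$
Put $W_N=\Omega\times I$. We choose the groups $I$ so large that $|W_{N+1}|\ge|W_N|+2$ for all $N$. On $W_N$ consider the following nine permutations:
\begin{itemize}
\item the right multiplications by $t_1,t_2,t_3$ on the coordinate $I$;
\item the maps $R_j:(x,i)\mapsto(\theta_{j,i}x,i)$, for $0\le j\le3$;
\item a cyclic permutation $\zeta$ of $W_N$, and the transposition $\zeta'$ of two points $w$ and $\zeta w$.
\end{itemize}
The last two generate the symmetric group of $W_N$. Let $\cl P$ be the resulting permutation algebra. From now on we use the same symbol for an operator depending on $N$ and for the sequence that it defines.

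We claim that $\cl P$ contains the algebra $\cl K$ of all sequences of operators on $\ell_2^0(W_N)$, extended by $0$, that tend to $0$ in norm. In each block, $h=(1-\zeta')/2$ is the rank one projection onto $\C(\delta_w-\delta_{\zeta w})$. Let $h_N$ be its $N$-th block, extended by $0$. The $N$-th block of $h\zeta^lh$ is a multiple of $h_N$. It equals $h_N$ if $l=|W_N|$, and it vanishes if $2\le l\le|W_N|-2$. Therefore
$$h\zeta^{|W_N|}h\in h_N+\mathrm{span}\{h_1,\dots,h_{N-1}\},$$
and by induction $h_N\in\cl P$ for all $N$. The images of $\delta_w-\delta_{\zeta w}$ under the symmetric group span $\ell_2^0(W_N)$, so the claim follows.

Let $P_0$ be the projection onto the constants in $\ell_2(I)$. By the spectral gap in Theorem \ref{lps} and functional calculus, $1\otimes P_0\in\cl P$. Hence $\cl P$ contains
$$(1\otimes P_0)R_j(1\otimes P_0)=M_j'\otimes P_0 .$$
Since $M_j$ and $M'_j$ are both doubly stochastic, $(M_j'-M_j)\otimes P_0\in\cl K$. Thus $M_j\otimes P_0\in\cl P$ for $0\le j\le3$. Functional calculus applied to $M_0\otimes P_0$ gives $JJ^*\otimes P_0\in\cl P$, and then
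$$Jb_jJ^*\otimes P_0=K\,(JJ^*M_jJJ^*)\otimes P_0\in\cl P\qquad(j=1,2,3).$$
The map $x\mapsto JxJ^*\otimes P_0$ is an injective $*$-homomorphism on $\prod M_{n'}$. It takes $b_1,b_2,b_3$ into $\cl P$, and it takes sequences tending to $0$ into $\cl K$. So it embeds $B$ into $\cl P$.
\end{proof}

\section{A decomposition of the Cayley graph}\label{s3}

In this section $\Gamma$ is the group associated with any admissible labelling of graphs satisfying \eqref{girth}. In particular all relators have girth greater than $100$. We start with a classical curvature count.

\begin{lem}\label{curv}
Consider a cycle that is a concatenation of at most three geodesics, called its sides, and a diagram for it as in \textup{(F2)}. Let $C\subset Y$ be the boundary of a face. Then at most $|C|/2$ edges of $C$ lie on any given side, and fewer than $7\lambda g(Y)$ edges of $C$ are interior to the diagram.
\end{lem}

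\begin{proof}
The first assertion holds because any two points of $C$ are at distance at most $|C|/2$. For the second we may assume that there are at least two faces. Let $\epsilon(\Pi)$ and $\iota(\Pi)$ be the numbers of exterior and interior arcs of a face $\Pi$. Once the vertices of degree $2$ are erased, all degrees are at least $3$, and Euler's formula gives
$$\sum\nolimits_\Pi\big(6-2\epsilon(\Pi)-\iota(\Pi)\big)\ge6 .$$
If $\epsilon(\Pi)\ge2$, then $\iota(\Pi)\ge\epsilon(\Pi)$, so the corresponding term is $\le0$. Suppose that $\epsilon(\Pi)=0$, or that $\epsilon(\Pi)=1$ with the exterior arc contained in one side. Then at least half of the boundary of $\Pi$ is interior, so $\iota(\Pi)>1/(2\lambda)=50$ and the term is negative. Each remaining face has a corner of the cycle inside its only exterior arc. There are at most three such faces, and each contributes at most $3$.

It follows that every term is $\ge-3$. This excludes $\epsilon(\Pi)=0$, and gives $\iota(\Pi)\le9-2\epsilon(\Pi)\le7$.
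\end{proof}

\begin{lem}\label{thin}
Let $\gamma,\gamma'$ be geodesics from $x,x'$ to $e$, and let $f$ be an edge. Assume either that $x=x'$ and $f$ lies on $\gamma$ but not on $\gamma'$, or that $f$ joins $x$ to $x'$ and lies on neither geodesic. Then $f$ belongs to a relator $Y$ such that $\gamma\cap Y$ and $\gamma'\cap Y$ both have length at least $g(Y)/3$.
\end{lem}

\begin{proof}
In the first case, take the shortest subpath of $\gamma$ that contains $f$ and has both ends on $\gamma'$, and close it up along $\gamma'$. In the second case, follow $f$ from $x$ to $x'$, then $\gamma'$ until it first meets $\gamma$, then $\gamma$ back to $x$. Either way we get a cycle through $f$ made of a subpath of $\gamma$, a subpath of $\gamma'$ and at most one more edge.

Let $C\subset Y$ be the boundary of the face containing $f$ in a diagram for this cycle. By Lemma \ref{curv}, each of $\gamma,\gamma'$ carries at least $|C|/2-1-7\lambda g(Y)\ge g(Y)/3$ edges of $C$.
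\end{proof}

\begin{dfn}
The \emph{far part} $E_Y$ of a relator $Y$ is the set of vertices $x\in Y$ from which some geodesic to $e$ begins with at least $g(Y)/3$ edges of $Y$.
\end{dfn}

The next statement is all that we need to know about $\Gamma$. It says that the Cayley graph is the union of a tree and of pairwise disjoint portions of relators.

\begin{pro}\label{dec}
\begin{itemize}
\item[\textup{(i)}] The sets $E_Y$ are pairwise disjoint.
\item[\textup{(ii)}] The Cayley graph has a spanning tree $\cl T$ such that each edge outside $\cl T$ is an edge of some relator $Y$ and has both ends in $E_Y$.
\item[\textup{(iii)}] The set $Y\setminus E_Y$ is contained in a ball of $Y$ of radius $2g(Y)/5$.
\item[\textup{(iv)}] If $Y_0$ is a relator containing $e$ and $Y\ne Y_0$, then $E_Y\cap Y_0=\emptyset$.
\end{itemize}
\end{pro}

\begin{proof}
(i) Suppose that $x\in E_Y\cap E_{Y'}$, where $Y\ne Y'$ and $g=g(Y)\le g(Y')$. Let $\gamma,\gamma'$ be the corresponding geodesics. Let $f$ be the edge of $\gamma$ that starts at distance $\lceil\lambda g\rceil$ from $x$. It lies in $Y$, at distance $\ge\lambda g$ from both ends of the path $\gamma\cap Y$. If $f$ were on $\gamma'$, then $Y\cap Y'$ would contain both $x$ and $f$, contradicting \eqref{piece}. So Lemma \ref{thin} gives a relator $Y''$ containing $f$ that meets both $\gamma$ and $\gamma'$ in length $\ge g(Y'')/3$.

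Assume $Y''\ne Y$. By \eqref{piece}, the path $\gamma\cap Y''$, which contains $f$, reaches neither end of $\gamma\cap Y$. It is therefore contained in $Y$, and its length is $<\lambda g(Y'')$ by \eqref{piece} again. This is absurd, so $Y''=Y$. But then $\gamma'\cap Y$ and $\gamma'\cap Y'$ are initial segments of $\gamma'$ of length $\ge g/3$, which contradicts \eqref{piece}.

(ii) Choose a geodesic $\gamma_x$ from each $x$ to $e$. The first edges of these geodesics form a spanning tree $\cl T$. An edge $f\notin\cl T$ joining $x$ to $x'$ lies on neither $\gamma_x$ nor $\gamma_{x'}$. Let $Y$ be given by Lemma \ref{thin}. As $x,x'\in Y$, the paths $\gamma_x\cap Y$ and $\gamma_{x'}\cap Y$ are initial segments. Hence $x,x'\in E_Y$.

(iii) Call $y\in Y$ an \emph{exit} if some geodesic from $y$ to $e$ meets $Y$ only at $y$. Each point of $Y\setminus E_Y$ is within $g(Y)/3$ of an exit. So it suffices to show that two distinct exits $y,y'$ are at distance $<\lambda g(Y)$.

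Let $\gamma,\gamma'$ be the corresponding geodesics. Let $\alpha$ be a geodesic from $y$ to $y'$, which lies in $Y$. Follow $\alpha$, then $\gamma'$ until it first meets $\gamma$, then $\gamma$ back to $y$. This is a cycle with three sides. In a diagram for it, consider a face with an edge on $\alpha$, and let $C\subset Y'$ be its boundary. Since $\gamma$ and $\gamma'$ have no edge in $Y$, Lemma \ref{curv} rules out $Y'=Y$. By \eqref{piece}, fewer than $\lambda g(Y')$ edges of $C$ lie on $\alpha$. By Lemma \ref{curv} again, $C$ then has edges on both of the other sides.

In a disc, at most one face has edges on all three sides. Indeed, two such faces and the outer region, each adjacent to the three sides, would give a planar drawing of $K_{3,3}$. So a single face borders the whole of $\alpha$. Thus $\alpha\subset Y\cap Y'$, and \eqref{piece} gives the required bound.

(iv) By convexity, every geodesic from a point of $Y_0$ to $e$ lies in $Y_0$. Now apply \eqref{piece}.
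\end{proof}

\section{Expanders and random codes}\label{s4}

We now fix a permutation algebra, given by $(W_N;\sigma_{1,N},\dots,\sigma_{k,N})$. We may assume that each term of this sequence is repeated infinitely often. Then we can delete finitely many terms without changing the algebra.

Choose a prime $p\equiv1\pmod 4$ so large that, with $m=(p+1)/2$ and $d=2(m-k)$,
\begin{equation}\label{pbig}
2\sqrt p+2k\le d/8 .
\end{equation}
For primes $q_N$ to be specified, let $Q_N$ and $t_1,\dots,t_m\in Q_N$ be as in Theorem \ref{lps}. Define a graph $X_N$ on $W_N\times Q_N$ by drawing, for $1\le j\le m$, an oriented edge of \emph{type} $j$
$$\text{from }(w,y)\text{ to }\begin{cases}(\sigma_{j,N}w,\,yt_j)&\text{if }j\le k,\\ (w,\,yt_j)&\text{if }j>k.\end{cases}$$
The sets $\{w\}\times Q_N$ are called \emph{fibres}. On each fibre the edges of type $>k$ form a $d$-regular graph. By Theorem \ref{lps} and \eqref{pbig}, its adjacency operator $A_N$ satisfies
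\begin{equation}\label{gap}
\|A_N|_{\ell_2^0(Q_N)}\|\le d/8 .
\end{equation}
Splitting off the projection onto the constants, we deduce that for any subset $U$ of a fibre
\begin{equation}\label{mix}
\|1_UA_N1_U\|\le d\,|U|/|Q_N|+d/8 .
\end{equation}

By \eqref{gap}, the fibres are connected and have diameter $O(\log q_N)$. By transitivity, $X_N$ is connected and $\diam X_N\le|W_N|+O(\log q_N)$. Moreover $X_N$ covers the Cayley graph of $Q_N$, so $g(X_N)\ge2\log_pq_N$. We choose the $q_N$ inductively, so large that $|W_N|\le\log q_N$ and \eqref{girth} holds. Then Theorem \ref{osa} applies.

We refine the labelling that it provides. An edge of type $j$ now receives the letter $(j,s)$, where $s$ is what the old labelling reads along its orientation. This is again an admissible labelling by a finite alphabet $S$, and each letter has a type.

The \emph{star} $\st_N(x)$ of a vertex $x\in X_N$ is the subset of $S\cup S^{-1}$ read on the edges leaving $x$. For each $j$ it contains exactly one letter of type $j$, and exactly one inverse of a letter of type $j$. Let $\Sigma$ be the finite set of all stars. Choose a vector space $V=\F_2^r$ over the two element field with $|\Sigma|\le2^{-12}|V|$, and identify $\Sigma$ with a subset of $V\setminus\{0\}$. Thus $\st_N\in V^{X_N}$. Orthogonal complements will refer to the standard bilinear form over $\F_2$.

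Let $b_N$ be the number of vertices in a ball of radius $2g(X_N)/5$ in $X_N$. Balls of radius less than $g(X_N)/2$ have the same size as in the $(p+1)$-regular tree, where the size grows by a factor of at least $p$ at each step. Hence
\begin{equation}\label{ball}
b_N\le p^{1-g(X_N)/10}\,|X_N|\le p\,q_N^{-1/5}\,|W_N|\,|Q_N| .
\end{equation}

\begin{lem}\label{code}
For all large enough $N$ there is a linear subspace $L_N\subset V^{X_N}$ with the following properties.
\begin{itemize}
\item[\textup{(a)}] $\st_N\in L_N$.
\item[\textup{(b)}] If $\xi\in L_N$ and $\xi\ne\st_N$, then each fibre contains at most $|Q_N|/4$ points $x$ with $\xi(x)\in\Sigma$.
\item[\textup{(c)}] Each non-zero element of $L_N^\perp$ has a support of size greater than $2b_N$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\kappa=|Q_N|$. Let $L_N$ be spanned by $\st_N$ and $\kappa$ independent uniform random vectors $\xi_1,\dots,\xi_\kappa\in V^{X_N}$. Then (a) holds, and $\xi=0$ satisfies (b) since $0\notin\Sigma$.

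There are fewer than $2^{\kappa+1}$ linear combinations of the generators that involve some $\xi_i$, and each of them is uniform on $V^{X_N}$. A uniform vector takes values in $\Sigma$ at more than $\kappa/4$ points of a given fibre with probability at most $2^\kappa(2^{-12})^{\kappa/4}=2^{-2\kappa}$. So (b) fails with probability at most $2^{1-\kappa}|W_N|$, which tends to $0$.

A given non-zero vector is orthogonal to all the $\xi_i$ with probability $2^{-\kappa}$. At most $(2^r|X_N|)^{2b_N}$ vectors have a support of size $\le2b_N$. By \eqref{ball}, the logarithm of this number is $O\big(\kappa\,q_N^{-1/5}(\log q_N)^2\big)=o(\kappa)$. So the probability that (c) fails also tends to $0$.
\end{proof}

We delete the finitely many $N$ for which Lemma \ref{code} does not apply, and let $\Gamma$ be the group associated with the remaining labelled graphs. If $Y$ is a copy of $X_N$, we write $L_Y$, $\st_Y$, $b_Y$ for $L_N$, $\st_N$, $b_N$ transported to $Y$. Fibres of $Y$ are defined in the same way. Let
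$$Z=\{z\in V^\Gamma:\ z|_Y\in L_Y\text{ for every relator }Y\}.$$
This is a compact abelian group, on which $\Gamma$ acts by $(yz)(x)=z(y^{-1}x)$. It is the dual of
$$\Lambda=V^{(\Gamma)}/\cl M,\qquad \cl M=\sum\nolimits_YL_Y^\perp,$$
where $V^{(\Gamma)}$ is the space of finitely supported functions. Our group is
$$G=\Lambda\rtimes\Gamma .$$
It is generated by $S$ and the functions supported at $e$, so it is finitely generated.

Infinitely many relators pass through each vertex, so we must check that the constraints leave enough configurations.

\begin{lem}\label{onto}
For any relator $Y_0$, the restriction map $Z\to L_{Y_0}$ is onto.
\end{lem}

\begin{proof}
By translation we may assume $e\in Y_0$. We claim that an element $\eta\in\cl M$ supported in $Y_0$ belongs to $L_{Y_0}^\perp$. Write $\eta=\eta_0+\eta_1+\dots+\eta_n$, where $\eta_i\in L_{Y_i}^\perp$, the relators $Y_0,\dots,Y_n$ are distinct, and $\eta_i\ne0$ for $i\ge1$. For $i\ge1$, split $\supp\eta_i$ into
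$$F_i=\supp\eta_i\cap E_{Y_i}\qquad\text{and}\qquad F_i'=\supp\eta_i\setminus E_{Y_i}.$$
By Proposition \ref{dec}(iii) we have $|F'_i|\le b_{Y_i}$. By Lemma \ref{code}(c) it follows that $|F_i|>|F_i'|$.

Let $x\in F_i$. By Proposition \ref{dec}(iv), $x\notin Y_0$, so $\eta_1(x)+\dots+\eta_n(x)=0$. Thus $x\in\supp\eta_l$ for some $l\ge1$ with $l\ne i$, and $x\in F'_l$ by Proposition \ref{dec}(i). The sets $F_i$ are disjoint, so $\sum|F_i|\le\sum|F'_i|$. This forces $n=0$ and proves the claim.

Any $\xi\in L_{Y_0}$ is therefore a linear form on $V^{Y_0}$ that vanishes on $\cl M\cap V^{Y_0}$. It extends to a linear form on $V^{(\Gamma)}$ that vanishes on $\cl M$. Such a form is an element of $Z$, and its restriction to $Y_0$ is $\xi$.
\end{proof}

\section{The spectral gap and the embedding}\label{s5}

Let $z\in Z$. The edge from $x$ to $xs$ labelled $s\in S$ will be called \emph{active} if $z(x)$ is a star containing $s$ and $z(xs)$ is a star containing $s^{-1}$. At each vertex there is at most one outgoing and one incoming active edge of each type.

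A relator $Y$ will be called \emph{marked} if $z|_Y=\st_Y$. In that case the active edges that touch $Y$ are exactly the edges of $Y$. So marked relators are connected components of the graph of active edges, and in particular they are pairwise disjoint. By Lemmas \ref{code}(a) and \ref{onto}, each relator is marked for some $z\in Z$.

Let $f_s\in C(Z)$ be the indicator function of the set of $z$ for which the edge labelled $s$ starting at $e$ is active. It is continuous because it depends on two coordinates only. Define elements of $C^*_r(G)$ by
$$v_j=\sum_{s\in S\text{ of type }j}u_s^{*}f_s\quad(1\le j\le m),\qquad T=\frac1d\sum_{j>k}(v_j+v_j^*).$$
The operator $\pi_z(v_j)$ moves $\delta_x$ along the outgoing active edge of type $j$ at $x$, and annihilates $\delta_x$ if there is none. Thus $d\,\pi_z(T)$ is the adjacency operator of the graph of active edges of type $>k$. All degrees in this graph are at most $d$.

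\begin{pro}\label{spec}
The spectrum of $T$ is contained in $[-1/2,1/2]\cup\{1\}$. Let $P\in C^*_r(G)$ be the spectral projection of $T$ for $\{1\}$. Then, for every $z\in Z$, the range of $\pi_z(P)$ consists of the functions that vanish outside the marked relators and are constant on each of their fibres.
\end{pro}

\begin{proof}
Fix $z$, and let $\Gamma_0$ be the set of vertices that lie in no marked relator. The operator $\pi_z(T)$ is block diagonal, with one block for each fibre of each marked relator and one block for $\Gamma_0$. On a fibre it is $A_N/d$. By \eqref{gap}, this operator fixes the constants and has norm $\le1/8$ on their orthogonal complement. In view of \eqref{cross}, it remains to show that the block for $\Gamma_0$ has norm $\le1/2$.

We split the active edges of type $>k$ in $\Gamma_0$ according to Proposition \ref{dec}(ii). Those that belong to $\cl T$ form a forest with degrees at most $d$. Its adjacency operator has norm at most $2\sqrt d$, which is $\le d/8$ by \eqref{pbig}.

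Each of the other edges is an edge of some relator $Y$, with both ends in
$$U_Y=\{x\in E_Y:\ z(x)\in\Sigma\}.$$
It lies inside a fibre of $Y$, since its type is $>k$. Also $Y$ is not marked, since it meets $\Gamma_0$. By Lemma \ref{code}(b), $U_Y$ occupies at most a quarter of each fibre of $Y$. By Proposition \ref{dec}(i), the sets $U_Y$ are pairwise disjoint. So the adjacency operator of these edges is dominated entrywise by a direct sum of operators of the form $1_UA_N1_U$ with $|U|\le|Q_N|/4$. By \eqref{mix} its norm is at most $d/4+d/8$.

Adding the two estimates gives $d/2$, as required.
\end{proof}

\begin{thm}\label{emb}
Any permutation algebra embeds into the reduced $C^*$-algebra of a finitely generated group. More precisely, with the above notation, the assignment $\sigma_j\mapsto Pv_jP$ $(1\le j\le k)$ extends to an injective $*$-homomorphism into $C^*_r(G)$.
\end{thm}

\begin{proof}
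Fix $z\in Z$. By Proposition \ref{spec}, the range of $\pi_z(P)$ is a direct sum indexed by the marked relators, in which a copy of $X_N$ contributes a copy of $\ell_2(W_N)$. For $j\le k$, the edges of type $j$ map the fibre over $w$ bijectively onto the fibre over $\sigma_{j,N}w$. Hence $\pi_z(Pv_jP)$ acts on this summand as $\sigma_{j,N}$.

Every $N$ occurs for some $z$. So by \eqref{cross}, for any $*$-polynomial $\Phi$ without constant term,
$$\|\Phi(Pv_1P,\dots,Pv_kP)\|=\sup_N\|\Phi(\sigma_{1,N},\dots,\sigma_{k,N})\|=\|\Phi(\sigma_1,\dots,\sigma_k)\| .\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Combine Theorems \ref{perm} and \ref{emb}.
\end{proof}

\begin{rem}
Since $C^*_r(G)\subset C^*_r(G*\Z)$, we may replace $G$ by $G*\Z$. By \cite{PaS}, the ambient algebra in Theorem \ref{main} and in Corollaries \ref{cos} and \ref{cap} can thus be taken simple with a unique tracial state.
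\end{rem}

\section{Consequences and questions}\label{s6}

\begin{proof}[Proof of Corollary \ref{cos}]
A separable operator space $E$ can be realized in $B(\ell_2)$. The map taking $x\in E$ to the sequence of its upper left $N\times N$ corners is a complete isometry into $\prod M_N$. Its range generates a separable RFD algebra, to which Theorem \ref{main} applies.
\end{proof}

\begin{rem}
Take $E=OH$, with its orthonormal basis $(T_j)$. The bilinear form given by $\varphi(T_i,T_j)=\delta_{ij}$ is jointly completely contractive, and $\sum_1^n\varphi(T_j,T_j)=n$. On the other hand
$$\Big\|\sum\nolimits_1^nT_j^*T_j\Big\|^{1/2}=\Big\|\sum\nolimits_1^nT_jT_j^*\Big\|^{1/2}=n^{1/4}$$
(see \cite{P2}). So the Grothendieck type inequality of \cite{JP} fails for this subspace of $C^*_r(G)$. By \cite[\S\S3--4]{P1}, this $C^*_r(G)$ is neither tight nor subexponential.
\end{rem}

\begin{proof}[Proof of Corollary \ref{cap}]
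By Grothendieck's criterion \cite[Theorem 1.e.4]{LT}, a Banach space $B$ fails the approximation property iff there are $x_n\in B$ and $\varphi_n\in B^*$ such that
\begin{equation}\label{ap}
\sum\|\varphi_n\|\,\|x_n\|<\infty,\qquad\sum\varphi_n(x)x_n=0\ \text{ for all }x\in B,\qquad\sum\varphi_n(x_n)=1 .
\end{equation}
By Szankowski's theorem \cite{Sz}, such sequences exist for $B=B(\ell_2)$. Let $E$ be the closed span of the $x_n$. Corollary \ref{cos} gives a complete isometry $\phi:E\to C^*_r(G)$. By the injectivity of $B(\ell_2)$, the inverse of $\phi$ extends to a complete contraction $\psi:C^*_r(G)\to B(\ell_2)$.

Put $x_n'=\phi(x_n)$ and $\varphi'_n=\varphi_n\circ\psi$. Then $\sum\|\varphi_n'\|\,\|x_n'\|<\infty$ and $\sum\varphi'_n(x'_n)=1$. For any $y\in C^*_r(G)$ we have
$$\sum\varphi_n'(y)x_n'=\phi\Big(\sum\varphi_n(\psi y)x_n\Big)=0.$$
So \eqref{ap} holds in $C^*_r(G)$.
\end{proof}

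The trace of the projection $P$ can be computed explicitly. See the introduction for the status of the next statement.

\begin{cor}\label{ctr}
There are a finitely generated group $G$ and a projection $P\in C^*_r(G)$ such that $\tau(P)$ is irrational. The Baum--Connes assembly map of $G$ is not onto.
\end{cor}

\begin{proof}
Let each $W_N$ be a single point, so that $X_N$ has a single fibre. By Lemma \ref{code}(c), the restriction of $L_N$ to any set of $b_N$ vertices is onto, so $\dim L_N\to\infty$. Before forming $\Gamma$, we pass to a subsequence along which $\dim L_N$ is strictly increasing with gaps tending to infinity.

Exactly $|X_N|$ copies of $X_N$ contain $e$. By Lemma \ref{onto}, each of them is marked with probability $1/|L_N|$. These events are pairwise disjoint, and on each of them $\langle\pi_z(P)\delta_e,\delta_e\rangle=1/|X_N|$. If $e$ lies in no marked relator, this coefficient is $0$. By \eqref{cross},
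$$\tau(P)=\sum\nolimits_N2^{-\dim L_N},$$
which is irrational. By L\"uck's theorem \cite{Lu}, the trace takes rational values on the range of the assembly map in $K_0(C^*_r(G))$.
\end{proof}

\begin{rem}
The group in Theorem \ref{main} has to depend on $A$. Indeed, the $3$-dimensional subspaces of a separable operator space form a separable set for the completely bounded Banach--Mazur distance. By \cite{JP}, the set of all $3$-dimensional operator spaces is not separable.
\end{rem}

\begin{rem}
A $C^*$-algebra that embeds into some $C^*_r(G)$ has a faithful tracial state. We do not know whether this is the only obstruction for separable algebras. Our groups contain expanders and have torsion, and the proof uses both features. In particular, it does not decide whether $C^*_r(G)$ has the approximation property when $G$ is exact, for instance when $G=SL_3(\Z)$.
\end{rem}

\end{document}
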